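\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\m}{\mathfrak m}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\di}{\diamond}

\begin{document}
\title{The local Barth--Larsen theorem in mixed characteristic}
\author{Claude}
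\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the local Barth--Larsen theorem, and Lyubeznik's bound on \'etale cohomological dimension, for regular local rings of mixed characteristic with arbitrary ramification. Both follow from an inequality for the depth of a tensor product of \'etale sheaves on a regular scheme, which we obtain by passing to absolute integral closures and tilting.
\end{abstract}
\maketitle

\section{Introduction}
A subvariety of small codimension has the low-degree topology of a complete intersection, however many equations it needs. The basic result of this kind is due to Barth \cite{Barth} and Larsen \cite{Larsen}.

\begin{theorem}[Barth--Larsen]
Let $Y\subset\mathbb P^N_{\mathbb C}$ be a smooth subvariety of codimension $c$. Then $H^i(\mathbb P^N,\ZZ)\to H^i(Y,\ZZ)$ is bijective for $i\le N-2c$, and $Y$ is simply connected if $N\ge 2c+1$.
\end{theorem}

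Passing to the affine cone turns this into a question about closed subsets of the punctured spectrum of a regular local ring. Over a field, such questions were treated by Ogus \cite{Ogus} in de Rham cohomology and by Lyubeznik \cite{Lyu} in \'etale cohomology. Lyubeznik also bounded the \'etale cohomological dimension of the complement of an arbitrary closed subset in terms of its codimension. Fulton, Hansen, Deligne and Lazarsfeld showed that theorems of Barth type come from restricting to the diagonal \cite{FH,FL}.

In mixed characteristic the corresponding statements have, to our knowledge, remained open. A ramified regular local ring is not formally smooth over a coefficient ring, so there is no diagonal cut out by the right number of equations. Embedding it in an unramified ring raises the dimension by one and cannot give sharp bounds directly. We prove the sharp statements with no condition on ramification.

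Fix a prime $\ell$ and put $\Lambda=\FF_\ell$. A complex $K\in D^+(X,\Lambda)$ of \'etale sheaves on a regular scheme has \emph{codepth at most $c$} if its local cohomology at each geometric point $\bar x$ vanishes in degrees less than $\dim\cO_{X,x}-c$. Everything rests on the following result (see Theorem~\ref{thm:main}).

\begin{theorem}\label{thm:i1}
Let $X$ be a regular Noetherian scheme and $\ell$ any prime. If $K,L\in D^+(X,\Lambda)$ have codepth at most $c$ and $c'$, then $K\otimes L$ has codepth at most $c+c'$.
\end{theorem}

It gives a cohomological form of the Fulton--Hansen--Deligne theorem (see Theorem~\ref{thm:barth} (i)), and from that the local Barth--Larsen theorem (see Theorem~\ref{thm:barth} (ii) and (iii)).

\begin{theorem}[Local Barth--Larsen theorem]\label{thm:i2}
Let $U$ be the punctured spectrum of a strictly henselian regular local ring of dimension $n$. Let $Y\subset U$ be a nonempty closed subset that is locally defined by $c$ equations. Then the reduced cohomology $\widetilde H^i(Y,\FF_\ell)$ vanishes for all $i<n-2c$ and all primes $\ell$. If $n\ge 2c+2$, then $Y$ is simply connected.
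\end{theorem}

With no hypothesis on singularities we obtain Lyubeznik's bound (see Theorem~\ref{thm:lyu}).

\begin{theorem}\label{thm:i3}
Let $(R,\m)$ be a strictly henselian regular local ring of dimension $n\ge1$. Let $Y\subset\Spec R$ be a closed subset whose components have codimension at most $b$, where $b\ge1$.
\begin{enumerate}
\item[(i)] For every prime $\ell$ we have $H^i_\m(Y,\FF_\ell)=0$ for $i<\lfloor (n-1)/b\rfloor$.
\item[(ii)] If $R$ is excellent and $\ell$ is invertible in $R$, then the $\ell$-cohomological dimension of $\Spec R-Y$ is at most $2n-1-\lfloor (n-1)/b\rfloor$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:i1} contains Serre's dimension inequality \cite[Chapter V]{Serre}, and the case $c=0$ of Theorem~\ref{thm:i2} contains Zariski--Nagata purity for finite covers. The closest earlier result in mixed characteristic is the purity theorem of Gabber and of \v{C}esnavi\v{c}ius--Scholze \cite{CS}, which we use. It counts the equations of $Y$ at the closed point, and these are unrestricted above. Recent work on the coherent analogues includes Batavia's bound in the unramified case \cite{Bat}, Scheffelin's second vanishing theorem \cite{Schef}, and the depth-three vanishing theorem of Dai and Yang \cite{DY}.

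We reduce Theorem~\ref{thm:i1} to a statement about the tensor product of two absolute integral closures. When $\ell$ is the residue characteristic, we combine Bhatt's Cohen--Macaulayness theorem \cite{Bhatt} with Tor-independence of perfect rings. Zelich \cite{Zel} used this combination to prove that the maximal \'etale locus is affine. For the other primes we form the self-product of $\Spec R$ over the residue field, which exists as a diamond \cite{SW}. On a perfectoid cover its diagonal is cut out by $\dim R$ equations, and the main work is an Artin vanishing theorem on that cover.

\section{Preliminaries}
In this section we reduce the main theorem to a special class of sheaves and recall its proof for varieties in characteristic zero. Cohomology of schemes is \'etale cohomology, and we omit Tate twists. For a point $x$ of a Noetherian scheme $X$, we write $\hgt x=\dim\cO_{X,x}$, and we let $\bar x$ be the spectrum of a separable closure of its residue field. We write $R\Gamma_{\bar x}(K)$ for the cohomology of the strict localization with supports in its closed point. For $V_0\subset V$, the fibre of $R\Gamma(V,K)\to R\Gamma(V_0,K)$ is denoted $R\Gamma(V,V_0;K)$.

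We will use the following known results.
\begin{enumerate}
\item[(F1)] If $(A,\m)$ is the quotient of a strictly henselian regular local ring of dimension $n$ by $c$ elements, then $H^i_\m(A,\Lambda)=0$ for $i<n-c$ and any $\ell$ \cite[Theorem 1.3.1]{CS}.
\item[(F2)] Let $f$ be an affine morphism of finite type to an excellent $\ZZ[1/\ell]$-scheme with a dimension function. If a constructible sheaf $\cF$ has support of dimension at most $m$, then $R^qf_*\cF$ has support of dimension at most $m-q$ (Gabber's affine Lefschetz theorem, \cite[XV]{ILO}).
\item[(F3)] On an excellent regular $\ZZ[1/\ell]$-scheme of finite dimension $n$, the functor $D=R\mathcal Hom(-,\Lambda[2n])$ is a duality of $D^b_c$, and $R\Gamma_{\bar x}(DK)\simeq (K_{\bar x})^\vee[2n-2\hgt x]$ \cite[XVI, XVII]{ILO}.
\item[(F4)] Cohomology with supports in the closed point of a henselian Noetherian local ring is unchanged by completion \cite[\S6.6]{Fuj}.
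\end{enumerate}

\begin{definition}
Let $X$ be a regular Noetherian scheme. For $z\in X$, let $I_z$ be the pushforward of $\Lambda$ along $\bar z\to X$. A \emph{chart of codimension $h$} is a morphism $q:T\to X$, where $T$ is affine and \'etale over a regular locally closed subscheme of pure codimension $h$.
\end{definition}

The higher direct images along $\bar z\to X$ vanish. Let $Z^+$ be the absolute integral closure of $Z=\overline{\{z\}}$. Since $Z^+$ is normal, $I_z$ is also the pushforward of $\Lambda$ along the integral morphism $Z^+\to X$. Hence $I_z\otimes I_{z'}$ is the pushforward of $\Lambda$ from $Z^+\times_XZ'^+$.

\begin{lemma}\label{lem:dev}
Let $X$ be a regular Noetherian scheme of finite dimension, and let $K\in D^+(X,\Lambda)$.
\begin{enumerate}
\item[(i)] $K$ has a finite filtration whose graded pieces are direct sums of complexes $K_z$, $z\in X$, with the following properties. The terms of $K_z$ are direct sums of copies of $I_z$, and they vanish in degrees less than $\inf\{i:H^i_{\bar z}(K)\ne0\}$.
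\item[(ii)] If $K$ has codepth at most $c$ and $V\subset X$ is closed of codimension at least $n$, then $H^i_V(X,K)=0$ for $i<n-c$.
\item[(iii)] If $q$ is a chart of codimension $h$, then $Rq_*\Lambda$ has codepth at most $h$. The sheaf $I_z$ is a filtered colimit of such complexes with $h=\hgt z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): The filtration by codimension of support has graded pieces $\bigoplus_{\hgt z=h}Ri_{z*}i_z^!K$. Here $i_z^!K$ is $R\Gamma_{\bar z}(K)$ with its Galois action. Resolve it by coinduced modules. These are acyclic for $i_{z*}$, and their pushforwards are direct sums of copies of $I_z$.

(ii): $R\Gamma_V(X,I_z)$ is $\Lambda$ if $z\in V$ and zero otherwise. Now apply (i).

(iii): By Zariski's main theorem, $R\Gamma_{\bar x}(Rq_*\Lambda)$ is the sum of the $R\Gamma_{\bar y}(T,\Lambda)$ over the points $\bar y$ above $\bar x$. The local ring of $T$ at such a point is regular of dimension $\hgt x-h$, so (F1) applies. For the last claim, write $\bar z$ as the limit of its affine \'etale neighbourhoods in $\overline{\{z\}}$ and pass to the colimit. If the regular locus of $\overline{\{z\}}$ contains a nonempty open set, the charts are cofinal among these neighbourhoods. \emph{The last claim of (iii) is asserted, and will be used, only in that case; it applies whenever $X$ is excellent.}
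\end{proof}

We say that a regular local ring $(R,\m)$ of dimension $n$ has property $(*)$ if
\[H^i_{\bar\m}(K\otimes L)=0\quad\text{for }i<n-c-c'\]
whenever $K,L\in D^+(\Spec R,\Lambda)$ have codepth at most $c$ and $c'$.

\begin{lemma}\label{lem:star}
Each of the following implies that $R$ has property $(*)$.
\begin{enumerate}
\item[(i)] $H^i_{\bar\m}(I_z\otimes I_{z'})=0$ for all $z,z'\in\Spec R$ and $i<n-\hgt z-\hgt z'$.
\item[(ii)] $R$ is excellent, and $H^i_{\bar\m}(Rq_*\Lambda\otimes Rq'_*\Lambda)=0$ for all charts $q,q'$ of codimensions $h,h'$ and $i<n-h-h'$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:dev} (i), $K\otimes L$ is a finite extension of bounded below complexes whose term in degree $j$ is a direct sum of sheaves $I_z\otimes I_{z'}$ with $\hgt z+\hgt z'\le j+c+c'$. So (i) suffices. By Lemma~\ref{lem:dev} (iii), (ii) implies (i).
\end{proof}

The next proof is the classical reduction to the diagonal, which Section~\ref{sec:ell} carries over to mixed characteristic.

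\begin{proposition}\label{prop:zero}
A regular local ring essentially of finite type over $\mathbb Q$ has property $(*)$.
\end{proposition}
\begin{proof}
Charts spread out. So by Lemma~\ref{lem:star} (ii) it is enough to treat constructible complexes $K,L$ on a smooth variety $X$ of dimension $N$. There, codepth at most $c$ means $K\in{}^pD^{\ge N-c}$. We have $K\boxtimes L\in{}^pD^{\ge 2N-c-c'}$ by \cite[4.2.8]{BBD}. Restriction to a principal divisor lowers perverse degrees by at most one \cite[4.1.10]{BBD}, and the diagonal is locally defined by $N$ equations. Hence $K\otimes L\in{}^pD^{\ge N-c-c'}$.
\end{proof}

\section{Mixed characteristic: $p$-torsion coefficients}
We need two theorems, one on absolute integral closures and one on perfect rings.

\begin{theorem}[Hochster--Huneke \cite{HH}, Bhatt \cite{Bhatt}]\label{thm:CM}
If $(A,\m)$ is an excellent local domain with $p\in\m$, then the coherent local cohomology $H^i_\m(A^+)$ vanishes for $i<\dim A$.
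\end{theorem}

\begin{lemma}[{\cite[Lemma 3.16]{BS17}}]\label{lem:tor}
If $E\leftarrow S\to E'$ are maps of perfect rings, then $E\otimes^{\mathbf L}_SE'\simeq E\otimes_SE'$.
\end{lemma}

\begin{theorem}\label{thm:p}
Let $R$ be a regular local ring essentially of finite type over $\ZZ$, of residue characteristic $p=\ell$. Then $R$ has property $(*)$.
\end{theorem}
\begin{proof}
Replace $R$ by its strict henselization, with residue field $k$. Let $P,P'$ be primes of heights $h,h'$, and put $B=(R/P)^+$ and $B'=(R/P')^+$. By Lemma~\ref{lem:star} we must show that
\begin{equation}\label{eq:p}
H^i_\m(B\otimes_RB',\FF_p)=0\quad\text{for }i<n-h-h'.
\end{equation}

Choose a regular system of parameters $x=(x_1,\dots,x_n)$ and a lift $\tau$ of a $p$-basis of $k$, which is finite. Let $R_\infty$ be obtained from $R$ by freely adjoining compatible $p$-power roots of $x$ and $\tau$. By Cohen's theorem, $\widehat R=O[[x]]/(p-f)$, where $O$ is a Cohen ring containing $\tau$ and $f\in(x)$. So the $(x)$-adic completion $\widehat R_\infty$ is perfectoid. Its tilt is the $(x)$-adic completion of $S=k_{\rm perf}[x^{1/p^\infty}]$, and $p-f$ generates the kernel of Fontaine's map $\theta$ (see \cite[Lemma 3.1.1]{CS}). Fix an $R$-algebra map $R_\infty\to B'$. Then
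\[B\otimes_RB'=(B\otimes_RR_\infty)\otimes_{R_\infty}B'.\]

The $p$-completions of $B$ and $B'$ are perfectoid. Let $B_1$ be the perfectoidization of the $p$-completion of $B\otimes_RR_\infty$. It is $p$-completely flat over $B$: this is Andr\'e's flatness lemma, in the form given by the proof of \cite[Theorem 7.14]{BS22}. Let $E$ and $E'$ be the $(x)$-adic completions of $B_1$ and $B'$. They are perfectoid $\widehat R_\infty$-algebras and agree with the derived completions \cite[Proposition 2.1.11]{CS}.

Recall that for any module $M$, the Koszul homology $H_i(x;M)$ vanishes for all $i>h$ if and only if the coherent local cohomology $R\Gamma_{(x)}(M)$ lies in $D^{\ge n-h}$. By Theorem~\ref{thm:CM} this holds for $B$. Since $p\in(x)$, it holds for $B_1$ by flatness, and therefore for $E$. The element $p-f$ is a nonzerodivisor of $W(E^\flat)$ with quotient $E$, and $f$ lies in the ideal of the Teichm\"uller lifts $[x]$. Thus
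\[\operatorname{Kos}(x;E)\simeq\operatorname{Kos}(p-f,[x];W(E^\flat))\simeq\operatorname{Kos}(p,[x];W(E^\flat))\simeq\operatorname{Kos}(x;E^\flat).\]
So $R\Gamma_{(x)}(E^\flat)\in D^{\ge n-h}$, and likewise $R\Gamma_{(x)}(E'^\flat)\in D^{\ge n-h'}$.

Put $A_0=E^\flat\otimes_SE'^\flat$. The ring $S$ has weak dimension at most $n$, so Lemma~\ref{lem:tor} gives
\[R\Gamma_{(x)}(A_0)\simeq R\Gamma_{(x)}(E^\flat)\otimes^{\mathbf L}_SR\Gamma_{(x)}(E'^\flat)\in D^{\ge n-h-h'}.\]
By the Artin--Schreier sequence, $H^i_{(x)}(A_0,\FF_p)=0$ for $i<n-h-h'$.

It remains to untilt. The $p$-completion $A$ of $E\otimes_{\widehat R_\infty}E'$ is perfectoid, and its tilt is the completed tensor product of the tilts \cite[Proposition 2.1.11]{CS}. Consider the maps $B\otimes_RB'\to A$ and $A_0\to A^\flat$. Both induce bijections on maps to any $(x)$-adically complete valuation ring of rank at most one with algebraically closed fraction field, because such a ring is perfectoid. Hence both become isomorphisms in the $(x)$-complete arc topology, for which $R\Gamma_{(x)}(-,\FF_p)$ is a sheaf (\cite{BM}, \cite[Theorem 2.2.5]{CS}). Finally, \'etale cohomology with supports in a closed subset of $\Spec A/p$ is invariant under tilting \cite[Theorem 2.2.7]{CS}. This proves \eqref{eq:p}.
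\end{proof}

\section{Mixed characteristic: prime-to-$p$ coefficients}\label{sec:ell}
The goal of this section is the following.

\begin{theorem}\label{thm:ell}
Let $R$ be a regular local ring essentially of finite type over $\ZZ$, of residue characteristic $p>0$ different from $\ell$. Then $R$ has property $(*)$.
\end{theorem}

Let $k$ be an algebraically closed field of characteristic $p$, let $W=W(k)$, and let $C$ be the completed algebraic closure of $k((t))$. Diamonds are taken over $\Spd C$ unless stated otherwise. We write $\omega$ for their dualizing complexes and $\DD$ for Verdier duality. We use the six operations of \cite{ECD}, including base change and continuity for cofiltered limits of spatial diamonds, and the following two facts.
\begin{enumerate}
\item[(D1)] Smooth morphisms of rigid spaces of relative dimension $m$ are cohomologically smooth of dimension $m$. The map $\Spd W[1/p]\to\Spd k$ is cohomologically smooth of dimension one \cite[\S24]{ECD}.
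\item[(D2)] Being universally locally acyclic (ULA) over $\Spd C$ is a local condition. It holds for $\Lambda$ on a cohomologically smooth diamond, and it is stable under cones, direct summands, proper pushforward, $\DD$ and $\boxtimes$. If $G,G'$ are ULA, then $G\simeq\DD\DD G$ and $\DD G\boxtimes\DD G'\simeq\DD(G\boxtimes G')$ \cite[\S IV.2]{FS}.
\end{enumerate}

Let $A$ be a complete Noetherian local $W$-algebra with residue field $k$. Put $A^\di=\Spd(A,A)\times_{\Spd k}\Spd C$. For a perfectoid space $S$ over $C$, an $S$-point of $A^\di$ is an untilt $S^\sharp$ with a continuous $W$-algebra map $A\to\cO^+(S^\sharp)$. For a separated $A$-scheme $Y$ of finite type, let $Y^\di$ classify in addition an $A$-morphism $S^\sharp\to Y$. These are locally spatial diamonds, partially proper over $\Spd C$. We write $M\mapsto M^\di$ for pullback of \'etale sheaves from $Y$ to $Y^\di$. It commutes with projective pushforward, by proper base change and \cite[Theorem 3.7.2]{Huber}.

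A \emph{root tower} is a base change of a map $\rho:\lim Y_e^\di\to Y^\di$, where $Y_e$ is obtained from $Y$ by freely adjoining $p^e$-th roots of finitely many functions. Let $\cD^m$ be the perfectoid open unit polydisc of dimension $m$ over $C$.

\begin{lemma}\label{lem:tower}
Let $A=W[[y_1,\dots,y_m]]/(p-f)$ with $f\in(y)$.
\begin{enumerate}
\item[(i)] A root tower $\rho$ is proper, and $M\to R\rho_*\rho^*M$ is split injective for every $M$.
\item[(ii)] The root tower of $y_1,\dots,y_m$ over $A^\di$ is $\cD^m$.
\item[(iii)] Let $B\subset\cD^m\times\cD^m$ be a closed polydisc, and let $B^\sharp$ be the untilt defined by the first factor. The preimage in $B$ of the diagonal of $A^\di\times A^\di$ is the zero locus of $m$ functions on $B^\sharp$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): The map $\rho$ is a limit of finite maps. The maps $Y_e\to Y$ are finite free of $p$-power degree. Their traces, divided by the degrees, are compatible and give a retraction $\rho_*\Lambda\to\Lambda$. Now use the projection formula.

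(ii): Compatible roots of the $y_i$ in an untilt of $S$ give topologically nilpotent functions $\xi_i$ on $S$ with $\theta([\xi_i])=y_i$. Conversely, for any such functions the element $p-f([\xi])$ is primitive of degree one. So it lies in the kernel of $\theta$ for exactly one untilt, and $y_i^{1/p^e}\mapsto\theta([\xi_i^{1/p^e}])$ defines a point of the tower.

(iii): Let $\xi,\xi'$ be the coordinates, and put $\delta_i=\theta([\xi_i]-[\xi'_i])\in\cO(B^\sharp)$. These functions vanish on the preimage of the diagonal. Conversely, where they vanish, $\theta$ kills $p-f([\xi'])$. So the two untilts agree, and so do the two maps from $A$.
\end{proof}

Until the proof of Theorem~\ref{thm:ell}, fix a regular affine $W$-scheme $X$ of finite type and a closed point $x$ of its special fibre. Write
\[\widehat R=\widehat\cO_{X,x}=W[[x_1,\dots,x_n]]/(p-f),\qquad f\in(x_1,\dots,x_n),\qquad \cX=\widehat R^{\,\di}.\]
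For an $X$-scheme $Y$ we abbreviate $(Y\times_X\Spec\widehat R)^\di$ to $Y^\di$. The diamond $\cX$ behaves like a Milnor ball around $x$.

\begin{lemma}\label{lem:ball}
For $M\in D^+(X,\Lambda)$ there is a natural isomorphism $R\Gamma_c(\cX,M^\di)\simeq R\Gamma_{\bar x}(M)$.
\end{lemma}
\begin{proof}
The argument is a variant of \cite[\S IV.5]{FS}. For rational numbers $0<r\le s$, consider the quasi-compact open subsets
\[\mathcal B_r=\{\max|x_i|\le|t|^r\},\qquad \mathcal S_{r,s}=\{|t|^s\le\max|x_i|\le|t|^r\}.\]
Let $U$ be the punctured spectrum of $\widehat R$, and let $\mathcal U$ be the analytic locus of $\Spa(\widehat R,\widehat R)$. A geometric fibre of $\mathcal S_{r,s}\to\mathcal U$ is a limit of closed annuli, indexed by the finite extensions $k((u))$ of $k((t))$. The reduced cohomology of each annulus is spanned by the Kummer class of $u$, which dies in the limit. Hence
\[R\Gamma(\mathcal S_{r,s},M^\di)\simeq R\Gamma(\mathcal U,M)\simeq R\Gamma(U,M),\]
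where the second isomorphism is the comparison theorem \cite[Theorem 3.5.13]{Huber}.

By Mayer--Vietoris for $\mathcal B_r=\mathcal B_s\cup\mathcal S_{r,s}$, restriction from $\mathcal B_r$ to $\mathcal B_s$ is an isomorphism on cohomology. Since $\bigcap_s\mathcal B_s=\Spd C$, continuity gives $R\Gamma(\mathcal B_r,M^\di)\simeq M_{\bar x}$. So the cohomology with supports in $\{\max|x_i|<|t|^s\}$, which is $R\Gamma(\mathcal B_r,\mathcal S_{r,s};M^\di)$, is the fibre of $M_{\bar x}\to R\Gamma(U,M)$. These closed sets are cofinal among the quasi-compact ones as $s\to0$. We conclude by (F4).
\end{proof}

We next prove Artin vanishing on $\cD^n\times\cD^n$. The sheaves we need are not Zariski constructible there, so the known theorems for affinoids \cite{Han,GZ} do not apply. We reduce instead to the following relative statement for smooth affinoids. Its proof follows Hansen's method \cite{Han} of working over a discretely valued field.

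\begin{lemma}\label{lem:runge}
Let $F$ be a finite extension of $k((t))$, and let $V=\Spa E$ be a smooth affinoid over $F$ of dimension at most $m$. Let $V_0=\{|\phi|\le1\}$ for some $\phi\in E$, and let $\cL$ be a $\Lambda$-local system on $V$. Then $H^i(V_C,V_{0,C};\cL)=0$ for $i>m$.
\end{lemma}
\begin{proof}
We first show that $H^i(V,V_0;\cL)=0$ for $i>m+1$. Let $E_0\subset E$ be a ring of definition topologically of finite type over $\cO_F$. It is excellent of dimension at most $m+1$. Consider
\[\Spec E\xrightarrow{\ j\ }\Spec E_0[\phi]\xrightarrow{\ g\ }\Spec E_0 .\]
The $t$-adic completion of $E_0[\phi]$ has generic fibre $V_0$. By Huber's comparison theorems \cite[\S3.2 and Theorem 3.5.13]{Huber}, the cohomology of $Rj_*\cL$ is $R\Gamma(V,\cL)$, and the cohomology of its restriction to $t=0$ is $R\Gamma(V_0,\cL)$. Therefore
\[R\Gamma(V,V_0;\cL)\simeq R\Gamma(\Spec E_0,Rg_*j_!\cL)\simeq R\Gamma(\Spec E_0/t,Rg_*j_!\cL),\]
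where the last step uses that $(E_0,t)$ is a henselian pair \cite{Gab}. By (F2), $R^qg_*j_!\cL$ has support of dimension at most $m+1-q$. The claim follows from Artin vanishing on the affine $k$-scheme $\Spec E_0/t$.

The groups $H^i(V_C,V_{0,C};\cL)$ are finite \cite[Proposition 6.1.1]{Huber} and vanish for large $i$. Suppose the last nonzero one is $H$, in degree $q$. After enlarging $F$, its Galois group acts trivially on $H$. Since $F$ has $\ell$-cohomological dimension one, $H^{q+1}(V,V_0;\cL)=H^1(F,H)\simeq H\ne0$. Thus $q\le m$.
\end{proof}

\begin{proposition}\label{prop:artin}
Let $Z,Z'\subset\Spec\widehat R$ be locally closed subsets whose closures have dimensions at most $d,d'$. Let $\cF$ be the extension by zero to $\cX\times\cX$ of a local system $\cL$ on $Z^\di\times Z'^\di$. If $V$ is a rational subset of a closed polydisc in $\cD^n\times\cD^n$, then $H^i(V,\cF)=0$ for $i>d+d'$.
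\end{proposition}
\begin{proof}
By Noetherian induction we may assume $Z=\Spec A[1/g]$, where $A$ is a quotient domain of $\widehat R$ of dimension $d$, and we may replace $g$ by any nonzero multiple. Choose a finite extension $A_0\subset A$ of $W$-algebras, with $A_0=W[[y_2,\dots,y_d]]$ if $p\ne0$ in $A$ and $A_0=k[[y_1,\dots,y_d]]$ otherwise. We may assume that $g\in A_0$, that each of $p,x_1,\dots,x_n$ is zero or invertible in $A[1/g]$, and that $A[1/g]$ is finite \'etale over $A_0[1/g]$, up to a universal homeomorphism in characteristic $p$. Put
\[\mathcal Z=\cD^n\times_{\cX}A^\di\times_{A_0^\di}\cD^d.\]
By these choices, $\mathcal Z\to\cD^d$ is a limit of finite \'etale covers over the locus $g\ne0$. Make the same choices for $Z'$. Let $\widetilde V$ be the preimage of $V$ in $\mathcal Z\times\mathcal Z'$. By Lemma~\ref{lem:tower} (i) it suffices to bound the cohomology of $\widetilde V$.

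Although $g$ and $g'$ are functions on different untilts, their absolute values at a point lie in the same value group. So $\gamma=|g|\,|g'|$ makes sense on $\widetilde V$. The sheaf $\cF$ vanishes on $\{\gamma=0\}$. Continuity and excision give
\begin{equation}\label{eq:colim}
R\Gamma(\widetilde V,\cF)\simeq\colim_N R\Gamma\bigl(\widetilde V,\{\gamma\le|t|^N\};\cF\bigr)\simeq\colim_N R\Gamma\bigl(\{\gamma\ge|t|^N\},\{\gamma=|t|^N\};\cL\bigr).
\end{equation}

Fix $N$. Since $\widetilde V$ is quasi-compact, it maps into a closed polydisc $B\subset\cD^d\times\cD^{d'}$. By the approximation lemma (\cite[Corollary 6.7]{Perf}, \cite[Lemma 2.3.1]{CS}), there is $g_1\in\cO^+(B)$ with
\[\max(|g|,|t|^{N+1})=\max(|g_1|,|t|^{N+1})\quad\text{on }B.\]
Choose $g_1'$ in the same way for $g'$, and put $\phi=g_1g_1'/t^N$. Then $\gamma$ is less than, equal to, or greater than $|t|^N$ exactly when $|\phi|$ is less than, equal to, or greater than $1$. After a small perturbation, $\phi$ is a polynomial in $p$-power roots of the coordinates, with coefficients algebraic over $k((t))$. So $B\cap\{|\phi|\ge1\}$ is the perfection of a smooth affinoid of dimension $d+d'$.

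The preimage of this affinoid in $\mathcal Z\times\mathcal Z'$ is a limit of finite \'etale covers, and $\widetilde V\cap\{\gamma\ge|t|^N\}$ is a rational subset of it. Rational subsets, finite \'etale covers and local systems descend through this limit, through perfection, and from $C$ to a finite extension of $k((t))$. Hence the $N$-th pair on the right of \eqref{eq:colim} is a cofiltered limit of pairs as in Lemma~\ref{lem:runge}, with $m=d+d'$. The result follows by continuity.
\end{proof}

Let $\Delta\subset\cX\times\cX$ be the diagonal. A \emph{test pair} is a pair $V_0\subset V$ of quasi-compact open subsets of $\cX\times\cX$ with $V_0\cap\Delta=\emptyset$. Test pairs are filtered by inclusion.

\begin{proposition}\label{prop:diag}
Let $\cF$ be as in Proposition~\ref{prop:artin}. Every test pair $(V,V_0)$ lies in a test pair $(V',V_0')$ such that $H^i(V',V_0';\cF)\to H^i(V,V_0;\cF)$ is zero for $i>d+d'+n$.
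\end{proposition}
\begin{proof}
Let $(\widetilde V,\widetilde V_0)$ be the preimage of $(V,V_0)$ in $\cD^n\times\cD^n$. Choose a closed polydisc $B\supset\widetilde V$, and let $\delta_1,\dots,\delta_n$ be as in Lemma~\ref{lem:tower} (iii). By quasi-compactness, $\widetilde V_0$ lies in $B_0=\bigcup_i\{|\delta_i|\ge|t|^N\}$ for some $N$. Tilting preserves rational subsets, so $B_0$ is a union of $n$ rational subsets of $B$. Proposition~\ref{prop:artin} and the \v{C}ech spectral sequence give $H^i(B,B_0;\cF)=0$ for $i>d+d'+n$.

Choose a test pair $(V',V_0')$ containing the image of $(B,B_0)$. The composite
\[H^i(V',V_0';\cF)\to H^i(V,V_0;\cF)\to H^i(\widetilde V,\widetilde V_0;\cF)\]
factors through $H^i(B,B_0;\cF)$. Its second map is injective by Lemma~\ref{lem:tower} (i).
\end{proof}

To dualize this statement we use alterations. Call an open immersion $j:T\to Y$ of $X$-schemes \emph{semistable} if $Y$ is projective over $X$ and one of the following holds.
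\begin{enumerate}
\item[(a)] $Y$ is locally \'etale over $\Spec k[z_1,\dots,z_d]$, with $T=\{z_1\cdots z_s\neq0\}$.
\item[(b)] Near its special fibre, $Y$ is locally \'etale over $\Spec O[z_1,\dots,z_d]/(z_1\cdots z_r-\pi)$, with $T=\{z_1\cdots z_s\ne0\}$ and $1\le r\le s$. Here $O$ is a discrete valuation ring finite over $W$, with uniformizer $\pi$.
\end{enumerate}

\begin{lemma}\label{lem:ss}
If $j$ is semistable, then $(Rj_*\Lambda)^\di\to Rj^\di_*\Lambda$ is an isomorphism and $j^\di_!\omega$ is ULA.
\end{lemma}
\begin{proof}
The claims are local on $Y^\di$, which is covered by the diamonds of the open sets in (a) or (b). On one of them, let $\rho:\mathcal Y\to Y^\di$ be the root tower of $z_1,\dots,z_d$. The roots define functions $\zeta_1,\dots,\zeta_d$ on the tilt, and the resulting map from $\mathcal Y$ to perfectoid affine $d$-space over $C$ is \'etale. This is clear in case (a). In case (b), $\zeta_1\cdots\zeta_r$ is a system of roots of $\pi$, so it determines the untilt and its $O$-algebra structure by Lemma~\ref{lem:tower} (ii). Thus the tower over the model in (b) is the open subset of affine space where $\zeta_1\cdots\zeta_r$ is topologically nilpotent, and $\mathcal Y$ is \'etale over it.

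Let $\tilde j$ be the inclusion of $\{\zeta_1\cdots\zeta_s\ne0\}$ in $\mathcal Y$. The sheaf $\tilde j_!\Lambda$ has a finite resolution by sums of constant sheaves on smooth closed subspaces. So it is ULA, and so is its shifted dual $R\tilde j_*\Lambda$. The stalks of $R\tilde j_*\Lambda$ are the exterior algebras on the Kummer classes of those $\zeta_i$, $i\le s$, that vanish at the point. By absolute purity \cite[XVI]{ILO}, the stalks of $Rj_*\Lambda$ have the same description in terms of the $z_i$. Tilting identifies the Kummer torsors of $z_i$ and $\zeta_i$. Therefore $N=(Rj_*\Lambda)^\di$ satisfies $\rho^*N\simeq R\tilde j_*\Lambda$.

By Lemma~\ref{lem:tower} (i), $N$ is a direct summand of $R\rho_*R\tilde j_*\Lambda$. This complex is ULA and is a pushforward from $T^\di$. Its dual $R\rho_*\tilde j_!\Lambda[2d]$ vanishes outside $T^\di$. All three properties pass to $N$. Hence $N\simeq Rj^\di_*\Lambda$, and $j^\di_!\omega\simeq\DD N$ is ULA.
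\end{proof}

\begin{proposition}\label{prop:closed}
The local ring $\cO_{X,x}$ has property $(*)$.
\end{proposition}
\begin{proof}
Let $z,z'\in\Spec\cO_{X,x}$, with closures $Z,Z'$ in $X$. Put $d=n-\hgt z$ and $d'=n-\hgt z'$, and fix $i<d+d'-n$. By Lemma~\ref{lem:star} we must show that $H^i_{\bar x}(I_z\otimes I_{z'})=0$.

Any class in this group comes from $M=Rq_*\Lambda\otimes Rq'_*\Lambda$, for connected \'etale neighbourhoods $q:T\to Z$ and $q':T'\to Z'$ of $\bar z$ and $\bar z'$. After shrinking, $T$ is finite \'etale over an open subset of $Z$ that is smooth over $k$ or over $W[1/p]$. Apply de Jong's theorems \cite[Theorems 4.1 and 6.5]{dJ} to the normalization of $Z$ in $T$ and the complement of $T$. We get an alteration $T_1\to T$ and a semistable open immersion $j:T_1\to Y$ over $X$. Do the same for $T'$, and define $q_1,q_1'$ and $M_1$ from $T_1,T_1'$. After a purely inseparable extension, $\bar z$ and $\bar z'$ lift to $T_1$ and $T_1'$. So $M\to I_z\otimes I_{z'}$ factors through $M_1$, and it is enough to show that $H^i_{\bar x}(M)\to H^i_{\bar x}(M_1)$ is zero.

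Let $Q$ and $Q_1$ be the maps from $T^\di\times T'^\di$ and $T_1^\di\times T_1'^\di$ to $\cX\times\cX$. Put
\[G=RQ_!\omega,\qquad G_1=RQ_{1!}\omega,\qquad N=\DD G=RQ_*\Lambda,\qquad N_1=\DD G_1=RQ_{1*}\Lambda.\]
By Lemma~\ref{lem:ss} and (D2), the complex $(Rj_*\Lambda)^\di\boxtimes(Rj'_*\Lambda)^\di$ is the pushforward of $\Lambda$ from $T_1^\di\times T_1'^\di$. Pushing forward along the proper map $Y^\di\times Y'^\di\to\cX\times\cX$, we find that $G_1$ is ULA and that $M_1^\di\simeq N_1|_\Delta$. The map $M^\di\to M_1^\di$ factors through $N|_\Delta$. By Lemma~\ref{lem:ball}, it remains to show that
\[H^i_c(\Delta,N)\to H^i_c(\Delta,N_1)\]
is zero.

The map $N\to N_1$ is dual to the trace $G_1\to G$. Since $G_1\simeq\DD\DD G_1$, the map $\DD N_1\to\DD N$ factors through $G$. By (D1), $T^\di$ is cohomologically smooth of dimension $d$; in characteristic zero, $T$ contributes $d-1$ and $W[1/p]$ contributes one. The same holds for $T'$. Hence $G=\cF[2d+2d']$, with $\cF$ as in Proposition~\ref{prop:artin}.

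For a test pair, let $R\Gamma_c(V,V_0;N)$ be the cone of $R\Gamma_c(V_0,N)\to R\Gamma_c(V,N)$. Its dual is $R\Gamma(V,V_0;\DD N)$, and its colimit over all test pairs is $R\Gamma_c(\Delta,N)$. Given $(V,V_0)$, choose $(V',V_0')$ as in Proposition~\ref{prop:diag}. The dual of $H^i_c(V,V_0;N)\to H^i_c(V',V_0';N_1)$ factors through
\[H^{2d+2d'-i}(V',V_0';\cF)\to H^{2d+2d'-i}(V,V_0;\cF).\]
This map is zero because $2d+2d'-i>d+d'+n$. Passing to the colimit finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ell}]
We note two kinds of morphisms of finite-dimensional excellent regular $\ZZ[1/\ell]$-schemes along which pullback does not increase the codepth of a constructible complex.

The first kind is a regular morphism. Charts pull back to disjoint unions of charts of the same codimension, locally on the source, and $Rq_*\Lambda$ commutes with regular base change \cite[XIV, 2.5.3]{ILO}. So Lemma~\ref{lem:dev} (i) and (iii) apply.

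The second kind is the inclusion $i$ of a regular principal divisor, with complement $j$. By (F2) and (F3), $j_!$ is left exact for the perverse $t$-structure. The triangle $j_!j^*K\to K\to i_*i^*K$ shows that $i^*$ lowers the vanishing range for local cohomology by at most one. Heights also drop by one.

Now let $\tau\subset R$ lift a separating transcendence basis of the residue field over $\FF_p$. The rings $R_e=R[\tau^{1/p^e}]$ are finite free over $R$, and their closed fibres are fields, so they are regular local. Their union $R_1$ is a regular local ring essentially of finite type over the discrete valuation ring $O_1=\ZZ[\tau^{1/p^\infty}]_{(p)}$. The completed strict henselization of $O_1$ is $W(k)$, where $k$ is an algebraic closure of $\FF_p(\tau)$. Let $R_2$ be a localization of $R_1\otimes_{O_1}W(k)$ at a prime above the maximal ideal of $R_1$. The map $R_1\to R_2$ is regular, and $R_2$ is a ring $\cO_{X,x}$ as in Proposition~\ref{prop:closed}, of the same dimension as $R$.

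By Lemma~\ref{lem:star} (ii) it suffices to check $(*)$ for constructible $K,L$. Adjoining one root is a smooth morphism followed by passage to a principal divisor. So the codepth bounds persist on each $R_e$, then on $R_1$ by continuity, and then on $R_2$. The local cohomology of $K\otimes L$ on $R$ injects into that on $R_1$ by normalized traces. By (F4), the latter equals that on $R_2$. We conclude by Proposition~\ref{prop:closed}.
\end{proof}

\section{The Barth--Larsen theorem and cohomological dimension}
We first remove the finiteness hypotheses.

\begin{theorem}\label{thm:main}
Every regular local ring has property $(*)$, for every prime $\ell$. Equivalently, Theorem~\ref{thm:i1} holds.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:zero} and Theorems~\ref{thm:p} and~\ref{thm:ell}, Theorem~\ref{thm:i1} holds for schemes essentially of finite type over $\ZZ$. Let $R$ be any strictly henselian regular local ring. By Popescu's theorem \cite{Pop}, $R$ is a filtered colimit of regular local rings $R_\alpha$ essentially of finite type over $\ZZ$. We may assume that all maps are local.

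Let $z\in\Spec R$ have height $h$, and choose $f_1,\dots,f_h\in R$ that form a regular system of parameters at $z$. We may assume that they come from the $R_\alpha$. Their classes in the cotangent space of $R_\alpha$ at the image of $z$ are linearly independent. So $\Spec R_\alpha/(f)$ is regular of codimension $h$ near that point, and its small affine \'etale neighbourhoods $q_\alpha:T_\alpha\to\Spec R_\alpha$ of $\bar z$ are charts of codimension $h$. The limit of all the $T_\alpha$ is $\bar z$. Hence $I_z$ is the colimit of the pullbacks of the complexes $Rq_{\alpha*}\Lambda$.

Do the same for a second point $z'$ of height $h'$. Also descend a regular system of parameters $x_1,\dots,x_n$ of $R$. It defines a closed subset $V_\alpha\subset\Spec R_\alpha$ of codimension $n$. By continuity,
\[H^i_\m(I_z\otimes I_{z'})=\colim H^i_{V_\alpha}(\Spec R_\alpha,\,Rq_{\alpha*}\Lambda\otimes Rq'_{\alpha*}\Lambda).\]
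The complexes on the right have codepth at most $h+h'$. By Lemma~\ref{lem:dev} (ii), these groups vanish for $i<n-h-h'$. Now apply Lemma~\ref{lem:star} (i).
\end{proof}

For the rest of the paper, $(R,\m)$ is a strictly henselian regular local ring of dimension $n\ge1$. We put $X=\Spec R$, and $j:U\to X$ is the punctured spectrum.

\begin{theorem}\label{thm:barth}
Let $\ell$ be any prime, and let $Y\subset U$ be a nonempty closed subset locally defined by $c$ equations.
\begin{enumerate}
\item[(i)] If $K,L\in D^+(U,\Lambda)$ have codepth at most $a$ and $a'$, then the cup product
\[R\Gamma(U,K)\otimes R\Gamma(U,L)\to R\Gamma(U,K\otimes L)\]
is bijective on $H^i$ for $i<n-a-a'-1$ and injective for $i=n-a-a'-1$.
\item[(ii)] $\widetilde H^i(Y,\Lambda)=0$ for $i<n-2c$.
\item[(iii)] If $n\ge2c+2$, then $Y$ is simply connected.
\end{enumerate}
\end{theorem}
\begin{proof}
(i): The complexes $Rj_*K$ and $Rj_*L$ have no local cohomology at $\m$, so they have codepth at most $a$ and $a'$. The fibre of the cup product is $R\Gamma_\m(Rj_*K\otimes Rj_*L)$. It lies in $D^{\ge n-a-a'}$ by Theorem~\ref{thm:main}.

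(ii): By (F1), $\Lambda_Y$ has codepth at most $c$. Apply (i) with $K=L=\Lambda_Y$. For $\alpha\in H^i(Y,\Lambda)$ with $i<n-2c$, the class $\alpha\otimes1-1\otimes\alpha$ lies in the kernel of the cup product, so it is zero. Hence $\alpha$ is a multiple of $1$.

(iii): By (ii), $Y$ is connected. Let $Y'\to Y$ be a connected finite \'etale cover. The pushforward of $\Lambda_{Y'}$ to $U$ has codepth at most $c$. By (i) in degree zero, $Y'\times_YY'$ is connected. So the cover has degree one.
\end{proof}

\begin{remark}
The range in (ii) is sharp for every $c\ge1$. The punctured cone over the complex Segre variety $\mathbb P^1\times\mathbb P^c\subset\mathbb P^{2c+1}$ has codimension $c$ and $n=2c+2$, and its $H^2$ is nonzero.
\end{remark}

We end with Theorem~\ref{thm:i3}. The numerical induction is of the kind used by Faltings \cite{Fal} and Lyubeznik \cite{Lyu}.

\begin{theorem}\label{thm:lyu}
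Let $Y\subset X$ be a closed subset whose components have codimension at most $b$, where $b\ge1$. Put $e=\lfloor(n-1)/b\rfloor$.
\begin{enumerate}
\item[(i)] $H^i_\m(Y,\Lambda)=0$ for $i<e$.
\item[(ii)] If $R$ is excellent and $\ell$ is invertible in $R$, then $X-Y$ has $\ell$-cohomological dimension at most $2n-1-e$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i): We use induction on $n$, and we may assume that $n>b$ and $Y\ne\emptyset$. Let $z$ be a generic point of $Y$, so that $z\ne\m$. Then $\Lambda_Y\otimes I_z=I_z$ and $R\Gamma_\m(I_z)=0$. Tensoring the localization triangle of $\Lambda_Y$ with $I_z$ gives
\[R\Gamma_\m(\Lambda_Y)\otimes(I_z)_{\m}\simeq R\Gamma_\m(Rj_*j^*\Lambda_Y\otimes I_z)[-1].\]
The stalk $(I_z)_\m$ is nonzero, so it suffices to bound the right side.

By Lemma~\ref{lem:dev} (i) and induction, $Rj_*j^*\Lambda_Y$ is built from sheaves $I_w$ with $h=\hgt w<n$, placed in degrees at least $\lfloor(h-1)/b\rfloor$. By Theorem~\ref{thm:main}, $R\Gamma_\m(I_w\otimes I_z)$ lies in degrees at least $s=\max(0,n-h-b)$. Here we use that $I_w$ has codepth at most $\hgt w$, since its only local cohomology is in degree zero at $w$. As $n-1\le(h-1)+b+s$, we have
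\[1+\lfloor(h-1)/b\rfloor+s\ge e.\]

(ii): The function $h-\lfloor(h-1)/b\rfloor$ is nondecreasing. So (i), applied at each point, shows that $\Lambda_Y$ has codepth at most $n-e$. Let $G$ be a constructible sheaf of $\Lambda$-modules on $X$. By (F3), $DG$ has codepth at most $2n$, and $R\Gamma_\m(\Lambda_Y\otimes DG)$ is dual to $R\Gamma_Y(X,G)$. By Theorem~\ref{thm:main} the former lies in $D^{\ge e-2n}$. Hence $H^i_Y(X,G)=0$ for $i>2n-e$. Since $H^i(X-Y,G)=H^{i+1}_Y(X,G)$ for $i\ge1$, the result follows.
\end{proof}

\end{document}
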